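# Sections of determinant bundles on projective planes: strange duality over the integers and on noncommutative planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Le Potier's strange duality on the projective plane in every characteristic, over $\mathbb Z$, and on every noncommutative projective plane. When one of the two classes has rank zero, the duality map is always bijective. When both have positive rank, it is bijective whenever it is nonzero. Its rank does not depend on the plane or on the characteristic.

## 1. Introduction

Let $v$ and $w$ be classes of Gieseker semistable sheaves on the projective plane such that $\chi(v\otimes w)=0$, and let $\mathfrak M(v)$ and $\mathfrak M(w)$ be their moduli stacks. Our semistable sheaves have dimension $1$ or $2$, and the slope $\mu$ is $+\infty$ in dimension $1$. We assume throughout that $\mu(v)+\mu(w)>-3$, so that $R\Gamma(F\otimes G)$ lies in degrees $0$ and $1$. The line bundle
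$$\det R\Gamma(F\otimes G)^{-1}=\Theta_w\boxtimes\Theta_v$$
then has a canonical section $\sigma$, which defines the strange duality map
$$\mathrm{SD}:H^0(\mathfrak M(w),\Theta_v)^*\longrightarrow H^0(\mathfrak M(v),\Theta_w).$$
A line bundle on a coarse moduli space has the same sections as its pull-back to the stack, so over $\mathbb C$ this is the usual map.

Suppose that $v$ has rank $r$, $c_1=0$ and $c_2=n$, and that $w=d\,[\mathcal O_\ell(-1)]$ for a line $\ell$. Then $\Theta_w$ is the $d$-th power of Donaldson's determinant bundle $\mathcal D$. For $d=1$, the map SD is the pull-back $\gamma^*$ by the jumping-lines map. Danila [Da1] proved that it is bijective for $r=2$, $d=1$, $n\le19$, and later for $r=2$, $d\le3$, $n\le5$ [Da2]. Abe [Ab] treated $r=2$, $d\le2$ and all $n$. The closest result is due to Yuan [Yu]: for $n\ge r$ the map SD is surjective, and it is bijective if $d\le3$ or $n\le r+1$. All these results concern the complex commutative plane.

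In this article a *plane* is a category $\operatorname{qgr}S$, where $S$ is a quadratic Artin–Schelter regular algebra of dimension $3$ over an algebraically closed field of any characteristic. The polynomial ring gives $\mathbb P^2$, and Sklyanin algebras give the general plane. Moduli spaces of torsion-free sheaves on these planes were constructed by Nevins and Stafford [NS]. We take $F$ to be a right module and $G$ a left module, and put $R\Gamma(F\otimes G)=R\mathrm{Hom}(G^\vee,F)$.

**Theorem 1.1.** *On every plane, in every characteristic, the following hold.*

1. *If $v$ or $w$ has rank zero, then* SD *is an isomorphism.*
2. *If both have positive rank, then* SD *is either zero or an isomorphism.*
3. *The rank of* SD *depends only on $v$ and $w$, and not on the plane or the field.*

The alternative in (2) is necessary, even on $\mathbb P^2_{\mathbb C}$ (Remark 6.3).

**Theorem 1.2.** *Suppose that $v$ or $w$ has rank zero, or that $\mathrm{SD}\ne0$. For sheaves on $\mathbb P^2_{\mathbb Z}$, the groups $H^0(\mathfrak M(v),\Theta_w)$ and $H^0(\mathfrak M(w),\Theta_v)$ are free of finite rank, they commute with base change to any field, and* SD *is an isomorphism of $\mathbb Z$-modules.*

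Taking $w=[\mathcal O_\ell(-1)]$ gives the following form of Danila's theorem.

**Corollary 1.3.** *For all $n\ge r\ge1$, the map*
$$\gamma^*:H^0(\mathbb P^{2*},\mathcal O(n))^*\to H^0(\mathfrak M(r,0,n),\mathcal D)$$
*is an isomorphism over $\mathbb Z$ and over every field.*

Danila's proof uses Kawamata–Viehweg vanishing and the complex representation theory of $\mathrm{SL}(3)$. Neither is available here. We follow instead the finite Quot scheme strategy of Belkale [Be] and Marian–Oprea [MO], which was used for quivers in [DSW] and for del Pezzo surfaces in [BGJ].

In Section 2 we realize various categories of semistable complexes as categories of modules. In Section 3 we study pairs $V\to B$, where $V$ is fixed and $B$ is semistable. We show that, if these pairs form a finite scheme $Z$, the determinant bundle has no higher cohomology and its sections restrict isomorphically to $Z$. The proof uses only the Koszul resolution of a diagonal. Section 4 compares semistable complexes with semistable sheaves. The main work is in Section 5, where we construct $V$ and prove that $Z$ is finite. The theorems are deduced in Section 6.

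## 2. Preliminaries

### 2.1. Planes

The ground field is $\Bbbk$. Objects of a plane are called sheaves. We use the following standard facts [ATV1, ATV2, DV, NS].

**(P1)** A plane is noetherian, Ext-finite and of homological dimension $2$. Its Grothendieck group, with the rank $r$, the degree $d$, the classes $[\mathcal O(j)]$ and the Euler form, is that of $\mathbb P^2$. Write $\mathrm{pt}$ for the point class and put
$$\mathsf p(t)=\tfrac12(t+1)(t+2),\qquad \Delta=\tfrac12\mu^2-\mathrm{ch}_2/r,\qquad \langle k,q\rangle=r_kd_q-r_qd_k.$$
Then
$$\chi(k,q)=r_kr_q\big(\mathsf p(\mu_q-\mu_k)-\Delta_k-\Delta_q\big),\qquad \chi(k,q)-\chi(q,k)=3\langle k,q\rangle,$$
the first formula being for nonzero ranks. The Gram determinant of $\chi$ is $1$.

**(P2)** The Serre functor is $\omega[2]$, where $\omega$ is an autoequivalence of the plane with $\omega\mathcal O(j)\cong\mathcal O(j-3)$. There is a natural transformation $g:\omega\to\mathrm{id}$. It is injective on torsion-free sheaves and on all shifts of a general line module.

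On $\mathbb P^2$, take for $g$ any nonzero cubic. Otherwise $S$ has a normal element $g$ of degree $3$, and $\operatorname{qgr}(S/gS)$ is the category of coherent sheaves on a plane cubic. This curve has trivial dualizing sheaf, so adjunction identifies $\omega$ with $-\otimes_SgS$.

**(P3)** The extension closure
$$\mathcal K_j=\langle\mathcal O(j-1)[2],\mathcal O(j)[1],\mathcal O(j+1)\rangle$$
is the heart of a bounded t-structure. It is the module category of an algebra $\Lambda$ of global dimension $2$, with three vertices, $3+3$ arrows and six quadratic relations. The plane is derived equivalent to $\Lambda$.

**(P4)** The derived dual $X\mapsto X^\vee$ is an anti-equivalence with the derived category of the opposite plane. A torsion-free sheaf has finite colength in its reflexive hull.

A slope-stable sheaf $F$ has $\chi(F,F)\le1$ by (P2). Hence slope-semistable torsion-free sheaves satisfy Bogomolov's inequality $\Delta\ge0$.

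### 2.2. Weights

The results of this subsection and the next are versions of known facts about Bridgeland stability on $\mathbb P^2_{\mathbb C}$ [ABCH, LZ]. We give proofs valid on every plane.

A *weight* is a real linear form $\theta$ on the Grothendieck group such that $\theta(\mathrm{pt})>0$ and the polynomial $\theta(t):=\theta(\mathcal O(t))$ has two real roots $t_1<t_2$. For a class of nonzero rank,
$$\theta(k)=r_k\big(\theta(\mu_k)-\theta(\mathrm{pt})\Delta_k\big).\tag{1}$$
Choose $\beta\in(t_1,t_2)$ and put $d_\beta=d-\beta r$. Let $\mathcal B_\beta$ be the heart of complexes $X$ in degrees $-1,0$ such that the Harder–Narasimhan slopes of $H^{-1}(X)$ are $\le\beta$ and those of $H^0(X)$ are $>\beta$. We have $d_\beta\ge0$ on $\mathcal B_\beta$. By (1) and Bogomolov's inequality,
$$0\ne X\in\mathcal B_\beta,\quad d_\beta(X)=0\quad\Longrightarrow\quad\theta(X)>0.\tag{2}$$

**Lemma 2.1.** *Given $X\in\mathcal B_\beta$ and $C\in\mathbb R$, the subobjects $Y\subset X$ with $\theta(Y)\ge C$ have finitely many classes. This holds locally uniformly in $\theta$.*

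*Proof.* Put $i=\lfloor\beta\rfloor+1$. Both $\mathcal O(i)$ and $\mathcal O(i-3)[1]$ lie in $\mathcal B_\beta$. Serre duality therefore gives $\chi(\mathcal O(i),Y)\le\hom(\mathcal O(i),X)$. We also have $0\le d_\beta(Y)\le d_\beta(X)$ and $-r(Y)\le r(H^{-1}X)$. Write
$$\theta=c_1\chi(\mathcal O(i),-)+c_2d_\beta-c_3r .$$
Then $c_1=\theta(\mathrm{pt})>0$ and $c_3=c_1\mathsf p(\beta-i)-\theta(\beta)>0$. A lower bound on $\theta(Y)$ thus bounds three independent linear forms on both sides. $\square$

The subobjects of $X$ maximizing $\theta$ are closed under sum and intersection. So there is a smallest one, $X^-$, and a largest one, $X^+$. Then $X^-\in\mathcal T_\theta$, $X^+/X^-\in\mathcal W_\theta$ and $X/X^+\in\mathcal F_\theta$, where:

- $\mathcal T_\theta$ consists of the objects whose nonzero quotients all have $\theta>0$;
- $\mathcal W_\theta$ consists of the *semistable* objects, those with $\theta=0$ whose subobjects all have $\theta\le0$;
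- $\mathcal F_\theta$ consists of the objects whose nonzero subobjects all have $\theta<0$.

The category $\mathcal W_\theta$ is abelian, and its simple objects are called *stable*. Put $\mathcal P=\langle\mathcal F_\theta[1],\mathcal T_\theta\rangle$. Every complex has a unique filtration with factors in
$$\dots,\ \mathcal W_\theta[1],\ \mathcal P,\ \mathcal W_\theta,\ \mathcal P[-1],\ \dots\tag{3}$$
and there are no nonzero morphisms from left to right. Let $\mathcal U_\theta$ be generated under extensions by $\mathcal W_\theta$ and the terms on its left. Let $\mathcal L_\theta$ be generated by $\mathcal W_\theta$ and the terms on its right.

**Lemma 2.2.** *Let $\mathcal A\subset\langle\mathcal P,\mathcal W_\theta,\mathcal P[-1]\rangle$ be the heart of a bounded t-structure. The same construction performed in $\mathcal A$ gives the same sequence (3). In particular, (3) does not depend on $\beta$.*

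*Proof.* For each of the hearts $\mathcal H=\langle\mathcal P,\mathcal W_\theta\rangle$ and $\mathcal H=\langle\mathcal W_\theta[1],\mathcal P\rangle$, we have $\mathcal A\subset\langle\mathcal H,\mathcal H[-1]\rangle$. So both are tilts of $\mathcal A$. Hence $\mathcal W_\theta\subset\mathcal A$, and the filtration (3) of an object of $\mathcal A$ is a filtration in $\mathcal A$. Its three factors are identified by the sign of $\theta$.

Now let $\beta<\beta'<t_2$, and let $G$ be slope-semistable with slope in $(\beta,\beta']$. Its subobjects in $\mathcal B_\beta$ are sheaves with all slopes in $(\beta,\beta']$. By (1), $G\in\mathcal F_\theta$, so $G[1]\in\mathcal P$. Thus the first assertion applies to $\mathcal A=\mathcal B_{\beta'}$. $\square$

Write $\theta\prec\theta'$ if $t_1<t_1'$ and $t_2<t_2'$.

**Lemma 2.3.** *If $\theta\prec\theta'$, then $\mathrm{Hom}(\mathcal U_{\theta'},\mathcal L_\theta)=0$. Consequently $\mathrm{Ext}^i(\mathcal L_\theta,\mathcal U_\theta)=0$ for $i\ge2$.*

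*Proof.* By inserting intermediate weights we may assume $t_1'<t_2$. Normalize so that $\theta(\mathrm{pt})=\theta'(\mathrm{pt})$. Then $\theta-\theta'$ is a positive multiple of $d_\beta$ for some $\beta\in(t_1',t_2)$. By (2), an object of $\mathcal B_\beta$ whose quotients all have $\theta'\ge0$ lies in $\mathcal T_\theta$. This proves the first assertion. The second follows by Serre duality, since $\omega$ lowers both roots by $3$. $\square$

### 2.3. Modules

**Lemma 2.4.** *If $j-1<t_1<j+1$ and $j<t_2$, then Lemma 2.2 applies to $\mathcal K_j$. Moreover, $X\mapsto X^\vee[1]$ takes $\mathcal W_\theta$ onto $\mathcal W_{\theta^*}$, where $\theta^*(t)=\theta(-t)$.*

*Proof.* The weight $\tau_m=\chi(\mathcal O(m+2),-)$ has roots $m$ and $m+1$. On its heart, $\tau_m(Y)\le\hom(\mathcal O(m+2),Y)$ by Serre duality. It follows that $\mathcal O(m)[1]$ and $\mathcal O(m+1)$ lie in $\mathcal W_{\tau_m}$.

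Choose $\beta\in(t_1,t_2)\cap(j,j+1)$. Then $\mathcal O(j+1)$, $\mathcal O(j)[1]$ and $\mathcal O(j-1)[1]$ lie in $\mathcal B_\beta$. Since $\tau_{j-1}\prec\theta$, the last of these lies in $\mathcal F_\theta$. So $\mathcal O(j-1)[2]\in\mathcal P$, which proves the first assertion.

Likewise $\theta^*\prec\tau_{-j}$ gives $\mathcal O(1-j)\in\mathcal T_{\theta^*}$, so Lemma 2.2 applies to $\theta^*$ and $\mathcal K_{-j}[-1]$. This heart is the image of $\mathcal K_j$ under $X\mapsto X^\vee[1]$. $\square$

Taking $j=\lfloor t_1\rfloor$, we see that $\mathcal W_\theta$ is the category of $\theta$-semistable $\Lambda$-modules in the sense of King [Ki]. For a fixed dimension vector, $\theta$ can be replaced by an equivalent rational weight. The stack $\mathfrak M_\theta(k)$ of objects of class $k$ is therefore a GIT quotient stack with projective coarse space. By Lemma 2.3 it is smooth of dimension $-\chi(k,k)$.

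Membership in $\mathcal U_\theta$ is an open condition on complexes. Indeed, it says that the $\Lambda$-module cohomology vanishes in positive degrees and that $H^0$ has no quotient with $\theta<0$. Dually, membership in $\mathcal L_\theta$ is open.

We shall often use the following count. Let $K\in\mathfrak M_\theta(k)$ and $Q\in\mathfrak M_{\theta'}(q)$ vary, and suppose that $R\mathrm{Hom}(Q,K)$ always lies in degrees $0,1$. Then the stack of extensions $K\to X\to Q$ has dimension
$$-\chi(k+q,k+q)+\chi(k,q).\tag{4}$$

## 3. Pairs and sections of the determinant bundle

Fix a weight $\theta$ and a nonzero class $b$ with $\mathfrak M=\mathfrak M_\theta(b)\ne\emptyset$. We use only that $\mathcal W=\mathcal W_\theta$ is a category of semistable modules on which $\mathrm{Ext}^{\ge2}$ vanishes. By passing to $\Lambda^{\rm op}$, every statement also holds with the arrows reversed.

### 3.1. The space of pairs

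Call a complex $P$ a *framing* if $R\mathrm{Hom}(P,F)$ lies in degree $0$ for all $F\in\mathcal W$. Projective modules are framings. A pair $\phi:P\to F$ with $F\in\mathfrak M$ is *stable* if $\phi$ factors through no proper subobject of $F$ in $\mathcal W$. Equivalently, $\mathrm{Hom}(F,F')\to\mathrm{Hom}(P,F')$ is injective for all $F'\in\mathcal W$.

Stable pairs have a smooth projective fine moduli space $N$, of dimension
$$n=\chi(P,b)-\chi(b,b).$$
For quivers without relations these are the smooth models of Engel and Reineke [ER].

To construct $N$, write $\mathfrak M=[R/G]$, and take the total space of the bundle $\mathrm{Hom}(P,F)$ over $R$. It is affine over $R/\!/G$. It has no further invariants, because scalars act on the fibres with weight one. A one-parameter subgroup having a limit corresponds to a filtration $(F_{\ge i})$ in $\mathcal W$ such that $\phi$ factors through $F_{\ge0}$. By the Hilbert–Mumford criterion, semistability and stability for the character $\det$ both coincide with stability of the pair. The stabilizers of stable pairs are trivial, so the relative GIT quotient is the required space.

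Replace $P$ by $P\oplus\Lambda^m$. As $m$ grows, the codimension of the unstable pairs in each fibre tends to infinity. Thus $N\to\mathfrak M$ is surjective for $m\gg0$. If scalars act trivially on a line bundle $L$, then for any given $i$,
$$H^i(\mathfrak M,L)=H^i(N,L)\qquad(m\gg0).\tag{5}$$

### 3.2. The diagonal

Let $C\to P\to F$ be the universal triangle on $N$. Subscripts $1,2$ will denote pull-backs to $N\times N$. By stability and the vanishing of $\mathrm{Ext}^2$,
$$\mathcal G=R\mathrm{Hom}(C_1,F_2)$$
is a vector bundle of rank $n$. The composite $C_1\to P\to F_2$ is a section $\delta$ of $\mathcal G$. It vanishes exactly when $\phi_2$ factors through $\phi_1$, and the resulting map $F_1\to F_2$ is then an isomorphism. So the zero scheme of $\delta$ is the diagonal; compare [KW].

**Lemma 3.1.** *The stack $\mathfrak M$ is irreducible.*

*Proof.* We use Mukai's argument, as in [KLS]. The K-theory class of $\mathcal G|_{N\times\{z\}}$ does not depend on $z$, and its top Chern class is $[z]$. Hence $N$ is connected. So is $\mathfrak M$, which is smooth. $\square$

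Computing with dimension vectors gives
$$\det\mathcal G=G'\boxtimes G'',\qquad G''=\det\mathrm{Hom}(P,F)\otimes\det R\mathrm{Hom}(b,F)^{-1}.$$
Restriction to the diagonal gives $G'\otimes G''=K_N^{-1}$.

**Proposition 3.2.** *Let $P'$ be another framing, and let $\mathcal E=\mathrm{Hom}(P',F)$. For $i<n$, the bundle $T=\bigwedge^i\mathcal E\otimes G''^{-1}$ on $N$ has no cohomology.*

*Proof.* Put $\mathcal C=\mathcal Hom(\mathcal E_1,\mathcal E_2)$. The complex $R\mathrm{Hom}(F_1,F_2)$ is $[\mathrm{Hom}(P,F_2)\to\mathcal G]$, in degrees $0,1$. The section $\phi_2$, followed by composition of morphisms, gives maps in the derived category
$$[\mathcal O\xrightarrow{\delta}\mathcal G]\longrightarrow R\mathrm{Hom}(F_1,F_2)\longrightarrow\mathcal C.$$
Their composite amounts to an extension
$$0\to\mathcal C\to\widetilde{\mathcal G}\to\mathcal G\to0$$
together with a lift $\tilde\delta$ of $\delta$. On the diagonal, $\tilde\delta$ is the identity section of $\mathcal C$, up to sign.

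In any characteristic there is a resolution
$$0\to\textstyle\bigwedge^i\mathcal G^*\to\dots\to\mathcal G^*\otimes S^{i-1}\widetilde{\mathcal G}^*\to S^i\widetilde{\mathcal G}^*\to S^i\mathcal C^*\to0.$$
Evaluation at $\tilde\delta$ maps it to the Koszul resolution of $\mathcal O_{\rm diag}$. Since $i<n$, the component of this chain map in degree $-n$ is zero. Therefore the composite
$$\textstyle\bigwedge^i\mathcal E\boxtimes\bigwedge^i\mathcal E^*\longrightarrow S^i\mathcal C^*\longrightarrow\mathcal O_{\rm diag}\longrightarrow\det\mathcal G^*[n]$$
vanishes, where the first arrow is given by $i\times i$ minors.

Up to a nonzero scalar, this composite is the Gysin image of $\mathrm{id}_T$ in
$$H^n\big(N\times N,(T^*\otimes K_N)\boxtimes T\big)=\bigoplus_j\mathrm{End}\,H^j(N,T).$$
By Serre duality, that image is the identity up to signs. Hence every $H^j(N,T)$ is zero. $\square$

### 3.3. Restriction to a finite scheme

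Let $a$ be a class with $\chi(a,b)=0$, and put $L=\det R\mathrm{Hom}(a,F)^{-1}$ on $\mathfrak M$.

**Theorem 3.3.** *Let $V$ be a complex of class $a+b$ such that $R\mathrm{Hom}(V,F)$ lies in degrees $0,1$ for all $F\in\mathcal W$. Suppose that there are only finitely many nonzero maps $V\to F$ with $F\in\mathfrak M$, up to isomorphism. Then there is a finite scheme $Z$, carrying a family of triangles $A\to V\to F$ with $F\in\mathfrak M$ and $V\to F$ nonzero, such that:*

1. *$H^i(\mathfrak M,L)=0$ for $i>0$, and $H^0(\mathfrak M,L)\cong H^0(Z,L)$;*
2. *the canonical section of $\det R\mathrm{Hom}(A_1,F_2)^{-1}$ on $Z\times Z$ is a nondegenerate tensor.*

*Proof.* Represent $V$ by a bounded complex of projectives, and cut it between degrees $-1$ and $0$. This gives a triangle $P'\xrightarrow{\varrho}P\to V$. The long exact sequence shows that $P$ and $P'$ are framings. We may add $\Lambda^m$ to both.

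The bundle $\mathcal E=\mathrm{Hom}(P',F)$ has rank $n$. Its section $f=\phi\varrho$ vanishes exactly on the stable pairs that factor through $V$. So its zero scheme $Z$ is finite. We have
$$L=\det\mathcal E\otimes G''^{-1},\qquad L\otimes\textstyle\bigwedge^{j}\mathcal E^*=\bigwedge^{n-j}\mathcal E\otimes G''^{-1}.$$
Assertion (1) follows from the Koszul resolution of $Z$, Proposition 3.2 and (5).

On $Z$, the map $\varrho$ lifts to $P'\to C$, with cone $A$. Hence, on $Z\times Z$,
$$R\mathrm{Hom}(A_1,F_2)=[\mathcal G\xrightarrow{J}\mathcal E_2],\qquad J\delta=0.$$
The section in (2) is $\det J$. By Cramer's rule it is killed by the ideal of the diagonal. After trivializing the line bundles, it therefore defines an $\mathcal O_Z$-linear map $\mathrm{Hom}_\Bbbk(\mathcal O_Z,\Bbbk)\to\mathcal O_Z$. The socle of the source at $z\in Z$ is spanned by evaluation at $z$. So it suffices to prove that $\det J$ is nonzero on $Z\times\{z\}$, near $(z,z)$. This needs an argument, since $Z$ is not assumed reduced.

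Work over $\mathcal O_{N,z}$, with all complexes represented by projectives. Take for $C$ the shifted cone of $\phi$, with its maps $i:F[-1]\to C$ and $p:C\to P$. Choose cocycles $e_l:P'\to F$ and $c_l:C\to F_z\otimes\mathcal O_{N,z}$ giving bases of $\mathcal E$ and $\mathcal G$. Let $f_l$ and $\delta_l$ be the coordinates of $f$ and $\delta$.

A homotopy between $\phi\varrho$ and $\sum f_le_l$ gives a graded map $j:P'\to C$ with
$$pj=\varrho,\qquad dj=\pm\sum f_l\,ie_l.$$
We also have $\phi_zp=\sum\delta_lc_l+dh$ for some $h$. Compose this with $j$. Since $\phi_z\varrho$ is a coboundary, we obtain
$$\sum\delta_l\,c_lj\equiv\pm\sum f_l\,hie_l\quad\text{modulo coboundaries}.$$
Apply a linear projection to $\mathcal E_z\otimes\mathcal O_{N,z}$ that sends cocycles to their classes. The images of the $c_lj$ form a matrix lifting $J$. At the closed point $dh=\phi_zp$, so $hi$ is an endomorphism of $F_z$ with $hi\phi_z=\pm\phi_z$. By stability it is $\pm1$, and the images of the $hie_l$ form a basis.

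Thus the regular sequence $(f_l)$ is obtained from the regular parameters $(\delta_l)$ by a matrix whose determinant is a unit times a lift of $\det J$. By Wiebe's theorem [Wi], such a determinant generates the socle of $\mathcal O_{Z,z}$. In particular it is nonzero. $\square$

### 3.4. Changing the plane

**Lemma 3.4.** *Whether $\mathfrak M_\theta(b)$ is empty does not depend on the plane or the field. If $H^1(\mathfrak M_\theta(b),L)=0$ on two planes, then $h^0(\mathfrak M_\theta(b),L)$ is the same on both.*

*Proof.* The six relations of $\Lambda$ give a geometric point of the integral scheme $\mathrm{Gr}(6,9)_{\mathbb Z}$. The construction of $N$ with $P=\Lambda^m$ gives a projective scheme over this base [Se].

Over a point coming from a plane, $\mathrm{Ext}^2(F,F)=0$ says that the Jacobian of the relations is surjective. So the family is smooth along that fibre. By properness, it is smooth over an open subset containing all planes. This open subset is connected, which gives the first assertion. The second follows from (5) and cohomology and base change: both numbers equal the value at the generic point. $\square$

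## 4. Critical values and semistable sheaves

Let $\theta$ be a weight, and let $v$ be a class with $r_v\ge0$, $\theta(v)=0$ and $d_\beta(v)>0$. For $\lambda\ge0$ put
$$\theta^\lambda=\theta+\lambda\langle v,-\rangle.$$
This is a weight, and $\beta$ lies between its roots. As $\lambda\to\infty$, the roots tend to $-\infty$ and $\mu(v)$.

Call $\lambda$ *critical* if some object of $\mathfrak M_{\theta^\lambda}(v)$ has a stable factor whose class is not proportional to $v$. By Lemma 2.4 the critical values are discrete. The stack is constant between consecutive critical values, and is contained in the stacks at those values.

**Proposition 4.1.**

1. *For $\lambda\gg0$ we have $\mathfrak M_{\theta^\lambda}(v)=\mathfrak M(v)$.*
2. *For all $\lambda\ge0$ we have $\mathfrak M(v)\cap\mathfrak M_\theta(v)\subset\mathfrak M_{\theta^\lambda}(v)$.*
3. *If $\lambda$ is not critical, the objects of $\mathfrak M_{\theta^\lambda}(v)$ outside $\mathfrak M(v)$ form a locus of codimension at least $2$.*

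*In particular, a general $\theta$-stable object of class $v$ is a Gieseker semistable sheaf.*

*Proof.* Let $F\in\mathfrak M(v)$. A subobject $Y\subset F$ in $\mathcal B_\beta$ is a sheaf, and the sheaf kernel of $Y\to F$ has slopes $\le\beta$. Hence
$$\langle v,Y\rangle\le0.\tag{6}$$
Equality holds only for subsheaves of slope $\mu(v)$. For these, the sign of $\theta(Y)$ compares the reduced Hilbert polynomials of $Y$ and $F$. This proves (2). With Lemma 2.1, it also shows that $F$ is $\theta^\lambda$-semistable for large $\lambda$.

Conversely, let $X$ be a stable factor of an object of $\mathfrak M_{\theta^\lambda}(v)$. By Lemma 2.2, $H^{-1}(X)$ has slopes $\le t_1$ and $H^0(X)$ has slopes $\ge t_2$. Thus
$$(\beta-t_1)\,r(H^{-1}X)\le d_\beta(v),$$
and $X$ is a sheaf once $\lambda$ is large. It has rank at most $r_v$ and no zero-dimensional subsheaf. Its slopes are $\ge\mu(v)$ once $t_2$ is close to $\mu(v)$. This holds for every factor, so all of them are slope-semistable of slope $\mu(v)$. The sign of $\theta$ now shows that they are Gieseker semistable, with classes proportional to $v$. So there are no large critical values, and (1) follows.

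For (3) it suffices to cross one critical value $\lambda$ upwards. Let $X$, of class proportional to $v$, be stable just below $\lambda$ and unstable just above. It has a subobject $K$ in $\mathcal W_{\theta^\lambda}$ with $\langle X,K\rangle>0$. Put $Q=X/K$. Since $\mathrm{End}(X)=\Bbbk$, we have $\mathrm{Hom}(Q,K)=0$. So $\chi(Q,K)\le0$, and
$$\chi(K,Q)=\chi(Q,K)-3\langle X,K\rangle\le-3.$$
By (4), these $X$ have codimension at least $3$. If any exist, then $\chi(v,v)<0$. Applying the same count to Jordan–Hölder filtrations then gives codimension at least $3$ for the semistable objects having such a factor. This proves (3).

The last assertion holds because stability persists for small $\lambda>0$. $\square$

Thus $\mathfrak M(v)$ is smooth and irreducible, and its global functions are constant. By Lemma 3.4, the classes of semistable sheaves are the same on all planes; we call them *semistable classes*.

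We may therefore use the classification of Drézet and Le Potier [DLP]. The semistable classes of positive rank are closed under duality, and none has $\chi(v,v)=0$. Those with $\chi(v,v)>0$ are multiples of *exceptional* classes $e$, which are semistable and satisfy $\chi(e,e)=1$.

**Lemma 4.2.** *Let $a$ and $k$ be semistable classes of positive rank, with $\chi(a,a)<0$ and $\mu_a-3\le\mu_k\le\mu_a$. Then $\chi(a,k)\le0$.*

*Proof.* If both inequalities are strict, Hom and $\mathrm{Ext}^2$ vanish by slopes. If $\mu_k=\mu_a$, then $\chi(a,k)=\chi(k,a)$ and both groups $\mathrm{Ext}^2$ vanish. Either the classes are proportional, or one of the two groups Hom vanishes by semistability. The case $\mu_k=\mu_a-3$ follows by Serre duality. $\square$

## 5. The subobjects of a general sheaf

Return to the classes $v,w$ of the introduction. For $G\in\mathfrak M(w)$ put $B=\omega(G^\vee)[1]$. Serre duality gives
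$$R\mathrm{Hom}(F,B)=R\Gamma(F\otimes G)^*[-1].$$
Suppose, by symmetry, that $r_v>0$. By Proposition 4.1 and Lemma 2.4, $F$ and $B$ are semistable for weights $\theta\prec\theta'$ whose root intervals overlap. By Lemma 2.3 this complex lies in degrees $0,1$, as claimed in the introduction. Its canonical section is $\sigma$.

Put $a=v$, $b=[B]$ and $u=a+b$. Then $\chi(a,b)=0$ and $\langle a,b\rangle>0$. Define
$$x=-\chi(-,b)=\chi(w^\vee,-),\qquad y=-\chi(a,-),\qquad \xi=\langle a,-\rangle,\qquad \eta=\langle-,b\rangle.$$
Exchanging $v$ and $w$ exchanges $x$ with $y$, and $\xi$ with $\eta$.

**For the rest of this section we assume $\chi(v,v)<0$, $\chi(w,w)<0$ and $r_v\ge r_w$.**

### 5.1. A pencil of weights

There is a real number $\beta$ such that
$$x(\beta)<0<y(\beta),\qquad d_\beta(a)>0,\qquad d_\beta(b)>0.$$
If $r_w=0$, take $\beta=\mu_v-\frac32$. Otherwise put $\rho=\sqrt{2\Delta+1/4}$. The first two conditions define intervals with centres $-\mu_w-\frac32$, $\mu_v-\frac32$ and radii $\rho_w$, $\rho_v$. Orthogonality gives $\mu_v+\mu_w>0$ and
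$$(\mu_v+\mu_w+\tfrac32)^2=\rho_v^2+\rho_w^2-\tfrac14 .$$
So $\mu_v+\mu_w+\frac32$ lies strictly between $\max(\rho_v,\rho_w)$ and $\rho_v+\rho_w$. The two intervals therefore meet, and their intersection lies in $(-\mu_w-3,\mu_v)$, as required.

Put $\zeta=\xi$ if $r_w>0$. If $r_w=0$, then $x$ is a positive multiple of $\xi$; in that case let $\zeta$ be an integral form with $\zeta(a)=0$ and $\zeta(\mathrm{pt})>0$. For a sufficiently small irrational $\varepsilon>0$, depending only on the classes, set
$$x'=x+\varepsilon\zeta,\qquad y'=y+\varepsilon\eta,\qquad m=x'+y',\qquad\theta_s=x'-sm\quad(0\le s\le1).$$
The integral classes killed by $x'$ are proportional to $a$, and those killed by $y'$ are proportional to $b$. Each $\theta_s$ is a weight with $\beta$ between its roots. We work in $\mathcal B=\mathcal B_\beta$ and write $\mathcal W_s,\mathcal U_s,\dots$ for the associated categories.

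**Lemma 5.1.** *If $0\ne X\in\mathcal W_s$, then $m(X)>0$.*

*Proof.* We may take $X$ stable. Since $x'(X)=s\,m(X)$ and $y'(X)=(1-s)m(X)$, it suffices to show that $x'(X)>0$ or $y'(X)>0$. The form
$$\ell=x'/x'(\mathrm{pt})+y'/|y'(\mathrm{pt})|$$
kills $\mathrm{pt}$ and is positive on $a$ and $b$. So it is a combination of $\xi$ and $\eta$ with positive coefficients. The same is true of $d_\beta$, and $d_\beta(X)>0$ by (2). If $\xi(X),\eta(X)\ge0$, then $\ell(X)>0$ and we are done.

If $\xi(X)<0$, then $\eta(X)>0$, $r_X>0$ and $\beta<\mu_X<\mu_a$. The class of $X$ is semistable by Proposition 4.1. For $\mu_X\ge\mu_a-3$, Lemma 4.2 gives $y(X)\ge0$. Otherwise $\mu_X$ lies between the roots of $y$, and (1) gives $y(X)\ge0$. In both cases $y'(X)>0$.

The case $\eta(X)<0$ is symmetric if $r_w>0$. If $r_w=0$, then $\ell(b)/\ell(a)\to\infty$ as $\varepsilon\to0$. So $\ell$ is a positive combination of $d_\beta$ and $\xi$, and again $\ell(X)>0$. $\square$

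Let $X_s^\pm$ be the extreme maximizers of $\theta_s$ in $X\in\mathcal B$. For $s'$ near $s$, Lemma 2.1 shows that the maximizers of $\theta_{s'}$ are among those of $\theta_s$. By Lemma 5.1, the only one is $X_s^-$ if $s'>s$, and $X_s^+$ if $s'<s$. These subobjects therefore form a finite decreasing filtration.

It follows that $\mathrm{Hom}(\mathcal W_{s'},\mathcal W_s)=0$ for $s<s'$. It also follows that the objects of $\mathcal U_s\cap\mathcal L_{s'}$ are those with a Harder–Narasimhan filtration whose factors lie in the $\mathcal W_t$, $s\le t\le s'$.

Put $\mathcal S=\mathcal U_0\cap\mathcal L_1$. The *phase* of a nonzero $X\in\mathcal S$ is $s(X)=x'(X)/m(X)\in[0,1]$. Put $s_u=x'(u)/m(u)$.

### 5.2. A numerical inequality

From now on we assume
$$\mathfrak M_{\theta_0}(a)\ne\emptyset\quad\text{and}\quad\mathfrak M_{\theta_1}(b)\ne\emptyset.\tag{H}$$

Let $\kappa$ span the real kernel of $(x,y)$. In the basis $(b,\kappa,a)$ the Gram matrix of $\chi$ is triangular. Its determinant is positive, so $\chi(\kappa,\kappa)>0$.

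Call a class *small* if it is the class of a nonzero object of $\mathcal S$ and has $m\le m(u)$.

**Lemma 5.2.** *There are finitely many small classes. Each of them satisfies*
$$\chi(a,k)\le0,\qquad\chi(k,b)\le0,\qquad\chi(k,a)\le0,\qquad\chi(b,k)\le0.$$

*Proof.* It suffices to treat the class $k$ of a stable $X\in\mathcal W_s$. Then $\chi(k,k)\le1$ and $0\le x'(k),y'(k)\le m(u)$. Since $\chi(\kappa,\kappa)>0$, this confines $k$ to a finite set independent of small $\varepsilon$. By integrality, $x(k),y(k)\ge0$ for $\varepsilon$ small. These are the first two inequalities.

If $\xi(k)\ge0$, then $\chi(k,a)=-y(k)-3\xi(k)\le0$. Otherwise $s>0$, $r_k>0$ and $\mu_k<\mu_a$. By Proposition 4.1 and (H), we can choose $X$ and $A\in\mathfrak M_{\theta_0}(a)$ to be Gieseker semistable sheaves. Then $\mathrm{Hom}(X,A)=0$ by phases, and $\mathrm{Ext}^2(X,A)=\mathrm{Hom}(A,\omega X)^*=0$ by slopes. So $\chi(k,a)\le0$.

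The last inequality is proved in the same way after dualizing. This also covers $r_w=0$, with $\mu_w=+\infty$. $\square$

Rescale $a$ and $b$ to positive multiples $\bar a,\bar b$ of square $-1$, and normalize $\chi(\kappa,\kappa)=1$. Write two small classes as
$$k=\alpha\bar a+\gamma\bar b+t\kappa,\qquad q=\alpha'\bar a+\gamma'\bar b+t'\kappa.$$
By Lemma 5.2, $\alpha,\gamma,\alpha',\gamma'\ge0$.

**Lemma 5.3.** *We have $\chi(k,q)<0$ in each of the following cases:*

1. *$tt'<0$;*
2. *$t=t'=0$ and $(\gamma,\alpha')\ne(0,0)$;*
3. *$t=0$ and $\alpha\gamma\ne0$.*

*In particular, if $k+q=u$, then $\chi(k,q)<0$ unless $k=a$.*

*Proof.* Put $c_a=\chi(\kappa,\bar a)$, $c_b=\chi(\bar b,\kappa)$ and $c=-\chi(\bar b,\bar a)>0$. The radical of the skew part of $\chi$ is spanned by $c_a\bar b+c\kappa+c_b\bar a$. It is also spanned by $\mathrm{pt}$, which has square zero. This gives
$$c(c+c_ac_b)=c_a^2+c_b^2,\qquad\text{hence}\qquad c+c_ac_b>0.$$
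Put $T=\chi(k,\kappa)=t+c_b\gamma$ and $T'=\chi(\kappa,q)=t'+c_a\alpha'$. Expanding both classes gives
$$\chi(k,q)=TT'-\alpha\alpha'-\gamma\gamma'-(c+c_ac_b)\gamma\alpha'.\tag{7}$$
Expanding only one of them and using Lemma 5.2 gives
$$\chi(k,q)\le t'T,\qquad\chi(k,q)\le tT'.$$

(1) Suppose $\chi(k,q)\ge0$. Then $t'T\ge0$ and $tT'\ge0$. Since $tt'<0$, this forces $T\ne t$, $T'\ne t'$ and $TT'\le0$. So $\gamma\alpha'>0$, and (7) is negative, a contradiction.

(2) Here $\chi(k,q)=-\alpha\alpha'-\gamma\gamma'-c\gamma\alpha'$, and $k,q\ne0$.

(3) Here $\chi(k,q)=\alpha\chi(\bar a,q)+\gamma\chi(\bar b,q)\le0$. Equality would give $y(q)=0$ and $x(q)+3\eta(q)=0$. Since $x(q),y'(q)\ge0$, all three of $x,y,\eta$ would vanish on $q$. These forms are independent, so $q=0$, which is excluded.

The last assertion follows from (1) and (2), since then $t'=-t$. $\square$

### 5.3. The sheaf $V$

**Proposition 5.4.** *The stack $\mathfrak M_{\theta_{s_u}}(u)$ is nonempty. Its general member $V$ is stable, is a Gieseker semistable sheaf, and has $g:\omega V\to V$ injective.*

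*Proof.* Consider the decompositions $u=k_1+\dots+k_p$ into classes of nonzero objects $X_i\in\mathcal W_{s_i}$, with $s_1>\dots>s_p$. There are finitely many, and $u=b+a$ is one. Choose one whose Harder–Narasimhan polygon in the $(x',y')$-plane has least area. Suppose $p\ge2$.

We claim that $\chi(k_i,k_{i+1})<0$ for some $i$. If all the $\kappa$-coordinates vanish, apply Lemma 5.3(2) to $k_1,k_2$. Otherwise they take both signs, since their sum is zero. Let $k_{i+1}$ be the first class whose coordinate has sign opposite to the first nonzero coordinate. If $k_i$ has nonzero coordinate, apply Lemma 5.3(1). If not, then $1<i<p$, so $0<s_i<1$ and Lemma 5.3(3) applies.

Put $X=X_i\oplus X_{i+1}$. As $X\in\mathcal B$, Serre duality and slopes show that $R\mathrm{Hom}(X,X)$ lies in degrees $0,1,2$. The stack of complexes is algebraic near $X$ [TV], and by obstruction theory it has dimension at least $-\chi(X,X)$ there. By (4), the objects of Harder–Narasimhan type $(k_i,k_{i+1})$ form a family of smaller dimension.

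So the open set $\mathcal U_{s_{i+1}}\cap\mathcal L_{s_i}$ contains an object of class $[X]$ with a different type. Its polygon is strictly smaller, because $(x',y')$ is injective on integral classes. Replacing $k_i,k_{i+1}$ by its factors contradicts minimality. Hence $p=1$.

By (4) and Lemma 5.3, the general $V$ is stable. Since $r_u\ge0$, it is a Gieseker semistable sheaf by Proposition 4.1. If $r_u>0$, then $g$ is injective on $V$ by (P2).

Suppose $r_u=0$. Injectivity of $g$ is an open condition, so by irreducibility one example in $\mathfrak M(u)$ suffices. In degree one, take a shift of a general line module. Any other primitive pair $(d,\chi)$ with $d>0$ is a sum $(d_1,\chi_1)+(d_2,\chi_2)$ with $d_i>0$ and $d_1\chi_2-d_2\chi_1=1$. By induction there are stable examples $F_1,F_2$ with these invariants. Since $\chi(F_2,F_1)=-d_1d_2<0$, there is a nonsplit extension of $F_2$ by $F_1$. It is stable, because the two vectors form a basis of $\mathbb Z^2$, and $g$ is injective on it. Direct sums give the nonprimitive classes. $\square$

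### 5.4. Finiteness

**Theorem 5.5.** *Let $V$ be general. Up to isomorphism, there are finitely many nonzero maps $A\to V$ with $A\in\mathfrak M_{\theta_0}(a)$, and their cones lie in $\mathfrak M_{\theta_1}(b)$. Likewise, there are finitely many nonzero maps $V\to B$ with $B\in\mathfrak M_{\theta_1}(b)$, and their fibres lie in $\mathfrak M_{\theta_0}(a)$.*

For example, let $v$ be the class of the ideal of $n$ points of $\mathbb P^2$, and let $w=[\mathcal O_\ell(-1)]$. Then $V=I_W(1)$ for a set $W$ of $n+2$ general points. The maps $A\to V$ correspond to the $\binom{n+2}{2}$ lines through two points of $W$.

*Proof.* Let $\Sigma$ be the set of subobjects $K\subset V$ in $\mathcal B$ such that $K$ and $Q=V/K$ are nonzero objects of $\mathcal S$. Each $K\in\Sigma$ is a sheaf. Its *gap* $s(Q)-s(K)$ lies in $(0,1]$ and takes finitely many values.

**Step 1: factorization.** Let $K\in\mathcal W_s$ have class $k$, and suppose $\theta_{s'}(u-k)=0$ with $s<s_u<s'\le1$. We claim that every nonzero $\iota:K\to V$ factors through some $K'\in\Sigma$ with $s(K')\ge s$ and $s(V/K')\le s'$.

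Indeed, the cokernel $Y$ of $\iota$ in $\mathcal B$ satisfies $\theta_{s'}(Y)=\theta_{s'}(\ker\iota)\le0$, with equality only if $\iota$ is injective. Since $k\ne u$, it follows that $Y\ne0$, and then that $Y/Y^-_{s'}\ne0$. Take $K'=\ker(V\to Y/Y^-_{s'})$. Then $K'\in\mathcal U_s\cap\mathcal L_{s_u}$ and $V/K'\in\mathcal U_{s_u}\cap\mathcal L_{s'}$, as required.

**Step 2: least gap.** Suppose $\Sigma\ne\emptyset$, and let $K\in\Sigma$ have least gap. Write $k,q$ for the classes of $K,Q$. If $K$ were not stable, a stable subobject of its first Harder–Narasimhan factor would have smaller gap. So $K$ is stable, and dually so is $Q$.

Apply Step 1 to any nonzero $\iota:K\to V$. The resulting $K'$ also has least gap, and has the same phase as $K$. So it is stable, and $K\to K'$ is an isomorphism. Thus *every nonzero map $K\to V$ is injective in $\mathcal B$, with stable cokernel.*

**Step 3: two bounds.** Put $h_j=\hom(K,\omega^jV)$ for $j=0,1$. For a nonzero $\iota:K\to V$ with cokernel $Q$, let
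$$O_j(\iota)=\{e\in\mathrm{Ext}^1(V,\omega^jK):\ \omega^j(\iota)\,e=0,\ e\,\iota=0\}.$$
An element of $O_j(\iota)$ is the boundary of a map $V\to\omega^jQ$ whose restriction to $K$ lifts to $\omega^jV$. The maps with zero restriction come from $\mathrm{Hom}(Q,\omega^jQ)$. This group is zero for $j=1$ and consists of scalars for $j=0$, so these maps have zero boundary. Hence $\dim O_j(\iota)$ is at most the rank of $\mathrm{Hom}(K,\omega^jV)\to\mathrm{Hom}(K,\omega^jQ)$. For $j=0$ this map kills $\iota$. Therefore
$$\dim O_1(\iota)\le h_1,\qquad\dim O_0(\iota)\le h_0-1.\tag{8}$$

**Step 4: generality of $V$.** For each small class, stratify the stack of pairs $(K,V)$ of stable objects into finitely many reduced irreducible strata on which $h_0$ and $h_1$ are constant. Take $V$ outside the images of the strata that do not dominate the second factor.

A tangent vector to the stratum through $(K,V)$ preserves every map $\psi:K\to\omega^jV$, for $j=0,1$. So it lies in the kernel of
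$$\Phi_\psi:\mathrm{Ext}^1(K,K)\oplus\mathrm{Ext}^1(V,V)\to\mathrm{Ext}^1(K,\omega^jV),\qquad(e,e')\mapsto\omega^j(e')\psi-\psi e.$$
By dominance this kernel has dimension at least $\mathrm{ext}^1(V,V)$. Hence $\operatorname{rk}\Phi_\psi\le\mathrm{ext}^1(K,K)=1-\chi(k,k)$. Since $K$ and $V$ are sheaves, we obtain
$$1-\chi(k,k)\ \ge\ \operatorname{rk}\Phi_\psi\ \ge\ h_j-\chi(k,\omega^ju)-\dim\operatorname{coker}\Phi_\psi.\tag{9}$$

For $j=0$, Serre duality identifies $(\operatorname{coker}\Phi_\iota)^*$ with $O_1(\iota)$. By (8) and (9),
$$\chi(k,q)\ge h_0-h_1-1.\tag{10}$$

Suppose $h_1>0$. Choose $0\ne\psi:K\to\omega V$ and put $\iota=g\psi$, which is nonzero by Proposition 5.4. The dual of $\operatorname{coker}\Phi_\psi$ consists of the $e\in\mathrm{Ext}^1(V,K)$ with $\psi e=0$ and $\omega(e)\psi=0$. For such $e$ we have $\iota e=0$. Naturality of $g$ gives $e\iota=\pm g\,\omega(e)\psi=0$. So $e\in O_0(\iota)$. Since $\chi(k,\omega u)=\chi(k,u)-3\langle k,u\rangle$, (8) and (9) give
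$$\chi(k,q)\ge h_1-h_0+3\langle k,u\rangle.\tag{11}$$
Adding (10) and (11) yields
$$2\chi(k,q)\ge3\langle k,u\rangle-1.$$
By (6), $\langle k,u\rangle\ge0$. So $\chi(k,q)\ge0$, and $k=a$ by Lemma 5.3. But then the inequality reads $0\ge3\langle a,b\rangle-1$, which is false.

Therefore $h_1=0$. Now (10) and Lemma 5.3 give $k=a$ and $h_0=1$. Both inequalities in (9) are then equalities for $\psi=\iota$. So the stratum is generically finite over the second factor, on the level of coarse spaces. A general $V$ thus admits only finitely many such $K$, each with a single map to $V$ up to scalars.

**Step 5: conclusion.** If $\Sigma$ is nonempty, its least gap is $1$, the largest possible value. So all its elements have least gap. In every case, $\Sigma$ is finite, and its elements are stable of class $a$ with stable quotients of class $b$.

By Step 1 with $(s,s')=(0,1)$, a nonzero map $A\to V$ factors through some $K\in\Sigma$. The map $A\to K$ is surjective because $K$ is stable, hence bijective because the classes agree. The argument for $V\to B$ is the same with the arrows reversed. $\square$

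## 6. Proof of the theorems

### 6.1. The hypothesis (H)

**Lemma 6.1.** *Suppose $r_w>0$ and $\mu_v+\mu_w\ge0$. If $\sigma(F,G)\ne0$, then $F$ is semistable for $x+\lambda\xi$ for all $\lambda\ge0$.*

*Proof.* Take $\beta=-\mu_w-\frac32$, so that $F\in\mathcal B_\beta$. By Proposition 4.1 and duality, $B$ is semistable for weights with $t_1$ close to $-\mu_w-3$ and $t_2$ arbitrarily large. In particular $B\in\mathcal B_\beta$.

Let $Q=F/F^-$, for the weight $x$. Lemma 2.3 and Serre duality give $\mathrm{Ext}^{\ge2}(Q,B)=0$. Also $\mathrm{Hom}(Q,B)\subset\mathrm{Hom}(F,B)=0$. So $x(Q)\ge0$, which forces $F^-=0$. Thus $F\in\mathcal W_x$, and Proposition 4.1(2) concludes. $\square$

**Lemma 6.2.** *In the situation of Section 5,* (H) *holds if $r_w=0$ or if $\sigma\ne0$.*

*Proof.* If $r_w>0$, apply Lemma 6.1 to both classes.

Let $r_w=0$. Then $\mathfrak M_{\theta_0}(a)=\mathfrak M(v)$ by Proposition 4.1(1). It remains to show that $b$ has semistable objects for every weight $\chi(a,-)-\lambda r$ with $\lambda>0$. This is true for large $\lambda$. Suppose that it first fails just below some $\lambda>0$.

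At $\lambda$, every semistable object of class $b$ has a semistable subobject of positive rank. Let $B_1$ be the smallest one of maximal rank, and let $B_2$ be the quotient. Then $\mathrm{Hom}(B_1,B_2)=0$, so $\chi(b_1,b_2)\le0$. For the general object, (4) forces $\chi(b_1,b_2)=0$.

The weight is $\chi(c,-)$ with $c=a-\lambda\,\mathrm{pt}$, and $\chi(c,c)<0$. The Gram matrix of $(b_2,b_1,c)$ is triangular with nonnegative determinant. So one of
$$\chi(b_1,b_1)=\chi(b_1,b),\qquad\chi(b_2,b_2)=\chi(b,b_2)$$
is nonnegative. Hence some stable factor $X$ satisfies
$$\chi(X,b)=-d_b\,d_{\mu_a}(X)\ge0\qquad\text{or}\qquad\chi(b,X)=-d_b\,d_{\mu_a-3}(X)\ge0.$$
We also have $d_{\mu_a-3/2}(X)>0$ by (2). In both cases it follows that $r_X\ne0$ and $\mu_a-3\le\mu_X\le\mu_a$.

By Proposition 4.1 and duality, one of $\pm[X]$ is a semistable class. Lemma 4.2 then gives $\chi(a,X)/r_X\le0$. But $\chi(a,X)=\lambda r_X$ with $\lambda>0$, a contradiction. $\square$

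### 6.2. Classes of negative square

Suppose $\chi(v,v)<0$ and $\chi(w,w)<0$. Passing to the opposite plane if necessary, assume $r_v\ge r_w$. By Lemma 3.4, (H) does not depend on the plane. If it fails, then by Lemma 6.2 both ranks are positive and SD is zero on every plane.

Suppose (H) holds, and put
$$H_a=H^0(\mathfrak M_{\theta_0}(a),\Theta_w),\qquad H_b=H^0(\mathfrak M_{\theta_1}(b),\Theta_v).$$
By Lemma 2.3, the complexes $R\mathrm{Hom}(A,B)$, $R\mathrm{Hom}(A,V)$ and $R\mathrm{Hom}(V,B)$ lie in degrees $0,1$ for all $A\in\mathcal W_0$ and $B\in\mathcal W_1$. In particular $\sigma$ defines an element of $H_a\otimes H_b$.

By Theorem 5.5, Theorem 3.3 applies to the maps $V\to B$, and the resulting scheme $Z$ maps to both stacks. The restriction of $\sigma$ to $Z\times Z$ is nondegenerate. Therefore
$$\operatorname{rank}\sigma\ \ge\ \operatorname{length}Z=\dim H_b.$$
The maps $A\to V$ give $\operatorname{rank}\sigma\ge\dim H_a$ in the same way. So $\sigma\in H_a\otimes H_b$ is nondegenerate. The higher cohomology vanishes by Theorem 3.3, so by Lemma 3.4 the rank of $\sigma$ does not depend on the plane.

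The weight $\theta_0$ is not critical for $a$. By irreducibility and Proposition 4.1(3), restriction to the common open substack followed by extension gives an injection
$$H^0(\mathfrak M(v),\Theta_w)\hookrightarrow H_a.$$
By duality we also get $H^0(\mathfrak M(w),\Theta_v)\hookrightarrow H_b$. The nondegenerate tensor $\sigma$ lies in the tensor product of these two subspaces. Both injections are therefore bijective, and SD is an isomorphism.

### 6.3. Exceptional classes

It remains to treat the case where one class, say $w$, is a multiple of an exceptional class. The rank and degree of an exceptional class are coprime, so its semistable sheaves are slope-stable and rigid. By irreducibility there is only one, say $E'$. It is reflexive, since otherwise its hull would have $\chi(E'^{**},E'^{**})>1$. The only sheaf in $\mathfrak M(w)$ is a power of $E'$. So $h^0(\mathfrak M(w),\Theta_v)=1$. Put $E=E'^\vee$, again a rigid slope-stable sheaf.

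If $\mu_v+\mu_w<0$, then $R\mathrm{Hom}(E,F)=0$ for all $F\in\mathfrak M(v)$, by slopes and orthogonality. So $\sigma$ trivializes $\Theta_w$, and SD is an isomorphism of lines.

Suppose $\mu_v+\mu_w\ge0$. For $\beta=\mu(E)-\frac32$, both $E$ and $\omega E[1]$ lie in $\mathcal B_\beta$. Thus $\mathrm{Ext}^{\ge2}(E,\mathcal B_\beta)=0$. By rigidity, a nonzero quotient $Y$ of $E$ has $\mathrm{Ext}^1(E,Y)=0$, hence $x(Y)>0$. So $E\in\mathcal T_x$, and $R\mathrm{Hom}(E,\mathcal W_x)=0$.

If $\sigma\ne0$ on one plane, then $\mathfrak M_{x+\varepsilon\xi}(v)$ is nonempty on all planes, by Lemmas 6.1 and 3.4. For small $\varepsilon$ its objects lie in $\mathcal W_x$, so $\sigma$ trivializes $\Theta_w$ on it. Proposition 4.1(3) then shows that SD is an isomorphism of lines on every plane.

Finally, we check that $\sigma\ne0$ on $\mathbb P^2_{\mathbb C}$ when $r_v=0$. The bundle $E$ is the last term of an exceptional triple of bundles $(E_1,E_2,E)$ with $\chi(E_1,E_2)=3r(E)$ and $E_1^\vee\otimes E_2$ globally generated [Dr, CHW]. A general map
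$$E_1^{\oplus r(E_2)}\to E_2^{\oplus r(E_1)}$$
is injective. Its cokernel $F$ has rank zero and degree $r(E)$, and satisfies $R\mathrm{Hom}(E,F)=0$. It is semistable, because its subsheaves have $\chi(E,-)\le0$. Every rank-zero class orthogonal to $E$ is a multiple of $[F]$, so $\sigma\ne0$. This completes the proof of Theorem 1.1. $\square$

### 6.4. The integers

The stacks $\mathfrak M(v)$ and $\mathfrak M(w)$ are smooth over $\mathbb Z$. Their two groups of sections embed in groups of sections on the smooth projective $\mathbb Z$-schemes of pairs. So they are free of finite rank.

The reduction modulo $p$ of each group injects into the corresponding space of sections over $\mathbb F_p$. By Theorem 1.1 the dimensions agree, so this injection is bijective. By Theorem 1.1 again, the determinant of SD is nonzero modulo every prime, hence equal to $\pm1$. This proves Theorem 1.2.

For Corollary 1.3, the coarse space of $\mathfrak M([\mathcal O_\ell(-1)])$ is the dual plane, and on it $\Theta_v=\mathcal O(n)$. $\square$

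**Remark 6.3.** On $\mathbb P^2_{\mathbb C}$, take
$$(\mu_v,\Delta_v)=\left(\tfrac3{10},\tfrac{119}{200}\right),\qquad(\mu_w,\Delta_w)=\left(\tfrac1{10},\tfrac{217}{200}\right),$$
with $r_v=10$ and $r_w$ sufficiently divisible. These classes are orthogonal, and they are semistable by [DLP]. Both have $\chi>0$, so every $F\otimes G$ has a nonzero section, and $\sigma=0$.

On the other hand, $R\Gamma(F(-3))=0$ for all $F\in\mathfrak M(v)$. So $\Theta_w$ is the determinant bundle of the class $w-r_w[\mathcal O(-3)]$, which has rank zero and positive degree. This bundle is semiample [HL, §8.2], so it has nonzero sections when $r_w$ is sufficiently divisible. The zero case in Theorem 1.1(2) therefore cannot be removed.

## 7. Conclusion

When $w$ has rank zero and $\chi(v,v)<0$, the stack $\mathfrak M_{\theta_0}(a)$ is $\mathfrak M(v)$. The proof therefore also gives
$$H^i(\mathfrak M(v),\Theta_w)=0\qquad(i>0)$$
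on every plane. In particular this holds for all positive powers of $\mathcal D$, in every characteristic.

Theorem 1.1(3) reduces the question of when SD is nonzero to $\mathbb P^2_{\mathbb C}$. We have not given a numerical criterion for this.
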